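\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ek}{\mathbf{e}_k}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Anharmonic chains with long-range interactions]{Superballistic scaling limits of deterministic anharmonic chains with long-range interactions}
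\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian chains in which particles at distance $n$ interact through $n^{-\theta}V$, where $\theta>1$ and $V$ is a uniformly convex polynomial of degree $m\ge4$. There is no noise, and the temperature and the anharmonicity are fixed. We determine the time scale of long waves for every $\theta$. For the Fermi--Pasta--Ulam--Tsingou chain ($m=4$), the frequency at wave number $k$ has order $|k|^{(\theta-1)/2}$ if $\theta<2$, $|k|^{\theta/4}$ if $2<\theta<4$, and $|k|$ if $\theta>4$, with explicit logarithms at $\theta=2,4$. If $\theta\le2$ or $\theta=4$, the equilibrium fluctuations converge to a Gaussian solution of a linear wave equation. If $2<\theta<4$ they are tight, and every limit point is a non-Gaussian solution of a nonlinear fractional wave equation with white noise velocity. Out of equilibrium we derive nonlinear nonlocal wave equations as hydrodynamic limits. No ergodic hypothesis is used.
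\end{abstract}

\maketitle

\section{Introduction}

Harmonic chains with a conservative noise are the usual solvable substitutes for anharmonic chains such as that of Fermi, Pasta, Ulam and Tsingou (FPUT). Their macroscopic behavior is well understood \cite{BBO,JKO,KO}: sound waves carry the mechanical energy on the ballistic scale, and the thermal energy moves later and superdiffusively. For anharmonic systems the Euler equations have been derived with the help of a noise, which supplies ergodicity \cite{OVY,BEO}. At fixed density and interaction, the derivations without noise that we know of concern solvable systems, such as hard rods and harmonic chains \cite{BDS,BHO}.

Suda \cite{S1,S2} extended the harmonic theory to couplings which decay like $n^{-\theta}$ in the distance $n$. For $1<\theta<3$, waves of length $N$ evolve in the \emph{superballistic} time $N^{(\theta-1)/2}\ll N$, according to
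\begin{equation}\label{eq:suda}
\partial_t^2\bar p=-C_1(\theta)(-\Delta)^{\frac{\theta-1}2}\bar p,\qquad C_1(\theta):=\int_0^\infty\frac{2-2\cos y}{y^\theta}\,dy .
\end{equation}
The extension to anharmonic chains is posed as an open problem in \cite{S1}. Two obstacles are named there: the canonical states are not understood, and it is unclear which variable is dual to the momentum.

We treat this problem for the Hamiltonian
\[
H=\sum_x\frac{p_x^2}2+\sum_x\sum_{n\ge1}n^{-\theta}V(q_{x+n}-q_x),\qquad\theta>1,
\]
on a ring of $N$ sites, at positive temperature and without noise. The only assumption on $V$ is the following.

\smallskip
$(V)$ \ $V(r)=br^m+\cdots$ is a polynomial of even degree $m\ge4$, and $V''>0$ on $\R$.
\smallskip

\noindent The main example is the long-range FPUT chain $V(r)=r^2/2+r^4/4$, which has been studied numerically in many variants; see \cite{CTB,DILL} and the review \cite{XLC}. Formal continuum limits are given in \cite{CNT}, and a Vlasov limit for Kac potentials with noise is proved in \cite{FM}. We find three phenomena. Put $\theta_c:=2+m/2$.

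\begin{description}
\item[A new superballistic exponent.] In equilibrium the mode with wave number $k$ has frequency of order $|k|^z$, where
\[
z=\frac{\theta-1}2\quad(\theta<2),\qquad z=\frac12+\frac{\theta-2}m\quad(2<\theta<\theta_c),\qquad z=1\quad(\theta>\theta_c).
\]
Theorem \ref{thm:scale} gives matching upper and lower bounds, including the logarithms at $2$ and $\theta_c$. So the harmonic chain has the wrong exponent for $2<\theta<\theta_c$, and the wrong threshold. For the FPUT chain $z=\theta/4$ in the window $2<\theta<4$. The simulations of Di Cintio, Iubini, Lepri and Livi \cite{DILL} were interpreted in terms of the harmonic dispersion relation, but the authors report deviations from it in precisely this window.

\item[Linear and nonlinear fluctuations.] If $\theta\le2$ or $\theta=\theta_c$, the fluctuation fields converge to a Gaussian solution of a linear wave equation (Theorem \ref{thm:linear}). For $\theta<2$ the equation is \eqref{eq:suda} with a thermally renormalized coefficient, and for $\theta=\theta_c$ it is the classical wave equation. If $2<\theta<\theta_c$, linearized hydrodynamics fails. Every limit point is non-Gaussian and solves
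\begin{equation}\label{eq:wave}
\partial_t^2u(y)=\int_0^\infty\Big[W'\big(u(y+\eta)-u(y)\big)-W'\big(u(y)-u(y-\eta)\big)\Big]\frac{d\eta}{\eta^\theta}
\end{equation}
with $W(r)=br^m$, and the spectral lines do not become sharp (Theorem \ref{thm:nonlinear}).

\item[Nonlinear hydrodynamics without ergodicity.] Larger perturbations of the Gibbs state also follow \eqref{eq:wave} (Theorem \ref{thm:hydro}). If $\theta<2$ and the displacement is of order one, then $W$ is a thermal average of $V$, determined by the infinite volume one-site law of the Gibbs state. For displacements much larger than the thermal ones, $W(r)=br^m$.
\end{description}

The proofs replace time averages by static estimates. In equilibrium we compare the moments of order $2$ and $-2$ of the spectral measure of a mode. Frequencies defined by such static averages are familiar from effective phonon theories; see for example \cite{Le}. We prove that the two moments always define comparable frequencies, and we decide, throughout the superballistic range, when they define the same one. To do so we view the Hessian of the potential as a network of random conductances, as Naddaf and Spencer did for gradient interfaces \cite{NS}. Here the conductances are unbounded, and their size has to be found together with the roughness of the field. Coquille, Dario and Le Ny \cite{CDL} obtained the same roughness exponents as lower bounds for the potentials $|r|^m$ with $0<m<2$, and conjectured that they are sharp. Their method uses Gaussian mixtures, which are not available for $m>2$.

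Out of equilibrium we use that the entropy relative to the Gibbs measure is conserved. A transport inequality of Bobkov and Ledoux \cite{BoL} then represents the configuration at any time as an equilibrium configuration plus a displacement, and the long bonds force this displacement to vary slowly. This gives local equilibrium. The limit is identified by the relative energy method of Dafermos \cite{Da}.

Several questions remain open. We do not prove uniqueness of the limit in Theorem \ref{thm:nonlinear}. In Theorem \ref{thm:hydro} we prove uniqueness only for $\theta<m-1$, and only while the solution is smooth. For $\theta>\theta_c$ we find the time scale of the fluctuations but not their limit. We show that the energy fluctuations are frozen on the superballistic scale, but we do not describe their later evolution.

Sections \ref{sec:not} and \ref{sec:dyn} introduce the notation and the model, and Section \ref{sec:main} states the results. Theorems \ref{thm:scale}--\ref{thm:hydro} are proved in Sections \ref{sec:p1}--\ref{sec:p4}. The appendices construct the limiting one-site law and smooth solutions of \eqref{eq:wave}.

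\section{Notations}\label{sec:not}

Let $\T=\R/\Z$ and $\Z_N=\Z/N\Z$, with $N\ge4$. Functions on $\Z_N$ are identified with periodic functions on $\Z$, and $\X_N$ is the space of real functions with zero sum. We write $\langle f,g\rangle=\sum_xf_xg_x$ and $\nabla_nf(x)=f_{x+n}-f_x$. A star denotes complex conjugation. The wave numbers are $\K_N=\{j/N:-N/2<j\le N/2,\ j\ne0\}$, and
\[
\ek(x):=e^{2\pi\ii kx},\qquad\hat f(k):=N^{-1/2}\langle\ek^*,f\rangle .
\]

An interval $B$ of length $\ell\le N$ is a set of $\ell$ consecutive sites in their natural order. The average of $g$ on $B$ is $g_B$, and
\[
\rho_B(g)^2:=\frac1\ell\sum_{x\in B}|g_x-g_B|^2=\frac1{\ell^2}\sum_{x<y\in B}|g_y-g_x|^2 .
\]
For $\ell\ge2$ we have $\rho_B(\ek)\asymp\min(1,\ell|k|)$. An \emph{$\ell$-partition} is a partition into intervals with lengths in $[\ell,2\ell)$. It exists for every integer $1\le\ell\le N$, and $\Pi$ denotes the operator which averages over its intervals.

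For a function $G$ on $\X_N$, the gradient is $\partial G$, and $\partial_fG=\langle f,\partial G\rangle$. For any differentiable $G$ we set
\[
G(a'|a):=G(a')-G(a)-\partial G(a)\cdot(a'-a).
\]
Relative entropy is denoted by $\Ent(\cdot|\cdot)$. For $u$ on $\T$ we put $\Delta_\eta u(y)=u(y+\eta)-u(y)$.

The relations $\lesssim$ and $\asymp$ hide constants which depend on $V$, on $\theta$, and on fixed exponents and test functions. They never depend on $N$, $n$, $k$, $\ell$ or $\e$. Dependence on $\e$ is shown by a subscript.

\section{The dynamics}\label{sec:dyn}

\subsection{The Hamiltonian and the Gibbs measure}

Adding an affine function to $V$ does not change the model, so we take $V(0)=V'(0)=0$. On $\X_N\times\X_N$ let $H(q,p)=\frac12\langle p,p\rangle+U(q)$, where
\begin{gather*}
U(q)=U_N(q):=\sum_{x\in\Z_N}\sum_{n\ge1}n^{-\theta}V(\nabla_nq(x))=\sum_{x,n}J_nV(\nabla_nq(x)),\\
J_n:=N^{-\theta}\cJ(n/N)\asymp n^{-\theta},\qquad\cJ(\eta):=\sum_{i\ge0}(\eta+i)^{-\theta}.
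\end{gather*}
Sums containing $J_n$ run over $1\le n<N$. The dynamics is $\dot q=p$, $\dot p=-\partial U(q)$. It is global, and it preserves the Gibbs measure $\nu_N\propto e^{-H}dq\,dp$. The temperature is set to one. Any temperature $T$ reduces to this case on replacing $V$ by $V/T$ and rescaling $p$ and $t$. Unless another law is specified, $\E$ and $\|\cdot\|_r$ are the expectation and the $L^r$ norm under $\nu_N$. Under $\nu_N$ the vector $p$ is standard Gaussian on $\X_N$ and independent of $q$.

Let $A=A(q)$ be the Hessian of $U$ on $\X_N$. For complex vectors with zero sum put
\[
|g|_A^2:=\sum_{x,n}J_nV''(\nabla_nq(x))|\nabla_ng(x)|^2,\qquad|h|_{A^{-1}}:=\sup_g\frac{|\langle h,g\rangle|}{|g|_A}.
\]
Given $0<\e<1$, we write $U=U^<+U^>$ and $A=A^<+A^>$ for the contributions of $n\le\e N$ and of $n>\e N$. By the Schwarz inequality,
\begin{equation}\label{eq:short}
|A^<f|_{A^{-1}}^2\le\langle f^*,A^<f\rangle .
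\end{equation}

Since $V''(r)\asymp(1+|r|)^{m-2}$, Taylor's formula gives
\begin{equation}\label{eq:breg}
V(a+d|a)\asymp(1+|a|)^{m-2}d^2+|d|^m .
\end{equation}
By Jensen's inequality, $\sum_{x\in B}|D_x-D_B|^r\le2|B|^{-1}\sum_{x<y\in B}|D_y-D_x|^r$. Hence, for any family of disjoint intervals of length at most $2\ell$,
\begin{equation}\label{eq:poinc}
\sum_B\sum_{x\in B}|D_x-D_B|^r\lesssim\ell^{\theta-1}\,U(q+D|q),\qquad r\in\{2,m\}.
\end{equation}

\subsection{Thermal dispersion relation and wave function}

Define
\begin{gather*}
\sigma_n:=\|\nabla_nq(0)\|_2,\qquad\kappa_n:=\E V''(\nabla_nq(0)),\qquad S(k):=\|\hat q(k)\|_2^2,\\
\Omega(k)^2:=4\sum_nJ_n\kappa_n\sin^2(\pi kn),\qquad\delta(k):=\Omega(k)^2S(k)-1 .
\end{gather*}
These quantities depend on $N$. The operator $\bar A:=\E A$ satisfies $\bar A\ek=\Omega(k)^2\ek$. For polynomials $G$, integration by parts gives
\begin{equation}\label{eq:ibp}
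\E\,\partial_fG=\E[G\,\partial_fU],\qquad\text{and in particular}\qquad\|\partial_fU\|_2^2=\langle f^*,\bar Af\rangle .
\end{equation}
Let $R(k):=\Omega(k)^2\hat q(k)-\widehat{\partial U}(k)$. Expanding the square and using \eqref{eq:ibp}, we get
\begin{equation}\label{eq:defect}
\|\widehat{\partial U}(k)\|_2=\Omega(k),\qquad\|R(k)\|_2^2=\Omega(k)^2\delta(k).
\end{equation}
In particular $S(k)\ge\Omega(k)^{-2}$. The wave function $\hat\psi(k):=\Omega(k)\hat q(k)+\ii\hat p(k)$ obeys
\begin{equation}\label{eq:psi}
\frac d{dt}\hat\psi(k,t)=-\ii\,\Omega(k)\hat\psi(k,t)+\ii R(k,t).
\end{equation}
When $\delta(k)$ is small, $\ii\operatorname{sgn}(k)\Omega(k)\hat q(k)$ is therefore the variable dual to the momentum. It takes the place of the generalized tension of \cite{S1}.

By time reversal symmetry and Bochner's theorem, there is a probability measure $\mu_k$ on $[0,\infty)$, the normalized dynamical structure factor, such that
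\[
\E[\hat p(k,t)\hat p(k,0)^*]=\int\cos(\omega t)\,\mu_k(d\omega).
\]

\subsection{Log-concave measures}

We use four known facts. Let $\nu\propto e^{-\Phi}$ be a probability measure on a Euclidean space, with $\Phi$ smooth and uniformly convex.

\smallskip
(F1) \cite{BrL}. $\Var_\nu G\le\int\langle\partial G,(\operatorname{Hess}\Phi)^{-1}\partial G\rangle\,d\nu$.

(F2) \cite[Theorem 7]{CW}. If $G$ is a polynomial and $1\le r<\infty$, then $\|G\|_{L^r(\nu)}\le C\|G\|_{L^1(\nu)}$. The constant depends only on $r$ and on the degree.

(F3) \cite{BoL}, in the form of \cite[Proposition 1]{CE}. For every probability measure $\mu\ll\nu$ there is a coupling of $X\sim\nu$ and $Y\sim\mu$ with $\E\,\Phi(Y|X)\le\Ent(\mu|\nu)$.

(F4) \cite[Theorems 5.1 and 5.14]{LV}. A linear image of $\nu$ in $\R^d$ with nonsingular covariance $\Sigma$ has a density bounded by $C_d(\det\Sigma)^{-1/2}$.
\smallskip

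By (F2), $\kappa_n\asymp(1+\sigma_n)^{m-2}$ and $\|V^{(i)}(\nabla_nq(x))\|_r\lesssim(1+\sigma_n)^{m-i}$. By (F1) and \eqref{eq:defect},
\begin{equation}\label{eq:BL}
NS(k)\le\E|\ek|_{A^{-1}}^2,\qquad N\Omega(k)^2\delta(k)\le\E|(A-\bar A)\ek|_{A^{-1}}^2 .
\end{equation}
Finally, suppose that $|G(q')-G(q)|^r\le K^rU(q'|q)$ for all $q,q'$, where $r\ge1$. As in Marton's argument \cite{Ma}, apply (F3) to the Gibbs measure conditioned on $\{\pm(G-\E G)\ge t\}$. This gives
\begin{equation}\label{eq:conc}
\nu_N(|G-\E G|\ge t)\le2e^{-(t/K)^r}.
\end{equation}

\section{Main Results}\label{sec:main}

\subsection{The time scale of long waves}

Put $\chi:=(\theta-2)/m$. For real $\ell\ge1$ define a displacement scale $s(\ell)$ and a time scale $\tau(\ell)$ by
\[
\big(s(\ell),\tau(\ell)\big):=\begin{dcases}
\big(1,\ \ell^{\frac{\theta-1}2}\big)&1<\theta<2,\\
\big(\log^{\frac1m}(1+\ell),\ \ell^{\frac12}\log^{\frac1m-\frac12}(1+\ell)\big)&\theta=2,\\
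\big(\ell^\chi,\ \ell^{\frac12+\chi}\big)&2<\theta<\theta_c,\\
\big(\ell^{\frac12}\log^{-\frac1m}(1+\ell),\ \ell\log^{-\frac1m}(1+\ell)\big)&\theta=\theta_c,\\
\big(\ell^{\frac12},\ \ell\big)&\theta>\theta_c .
\end{dcases}
\]

\begin{theorem}\label{thm:scale}
Let $\theta>1$. Uniformly in $N$, $1\le n\le N/2$ and $k\in\K_N$, with $\tau=\tau(1/|k|)$,
\[
\sigma_n\asymp s(n),\qquad S(k)\asymp\Omega(k)^{-2}\asymp\tau^2,\qquad\int\big((\omega\tau)^2+(\omega\tau)^{-2}\big)\mu_k(d\omega)\lesssim1 .
\]
\end{theorem}

The last bound says that the law of $\omega\tau$ under $\mu_k$ is tight in $(0,\infty)$. No macroscopic part of the mode is faster or slower than $\tau$. Two consequences concern a tagged particle and the energy
\[
e_x:=\frac{p_x^2}2+\frac12\sum_nJ_n\big(V(\nabla_nq(x))+V(\nabla_nq(x-n))\big).
\]

\begin{corollary}\label{cor}
(a) Let $\theta>2$. There is $c>0$ such that $\|q_0(\tau(\ell))-q_0(0)\|_2\asymp s(\ell)$ for $1\le\ell\le cN$. For $m=4$ and $2<\theta<4$, the mean square displacement thus has order $t^{2-4/\theta}$.

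(b) Let $\theta\le\theta_c$. Then $\tau(1/|k|)\,\|\frac d{dt}\hat e(k,t)\|_2\to0$ as $k\to0$, uniformly in $N$.
\end{corollary}

Part (b) is the anharmonic counterpart of the separation of the mechanical and thermal time scales found in \cite{S1}.

\subsection{Equilibrium fluctuations}

For $\theta<2$, Appendix \ref{app:marg} shows that the law of $q_0$ under $\nu_N$ converges, with all its moments, to a law $\varpi$. Set
\[
\bar V(r):=\iint V(r+a-a')\,\varpi(da)\varpi(da').
\]

\begin{theorem}\label{thm:linear}
Let $\theta\le2$ or $\theta=\theta_c$, and define
\[
(T_N,\omega_j):=\begin{dcases}
\Big(N^{\frac{\theta-1}2},\ \sqrt{\bar V''(0)C_1(\theta)}\,|2\pi j|^{\frac{\theta-1}2}\Big)&1<\theta<2,\\
\big(\Omega(1/N)^{-1},\ |j|^{1/2}\big)&\theta=2,\\
\big(\Omega(1/N)^{-1},\ |j|\big)&\theta=\theta_c .
\end{dcases}
\]
For every integer $j\ne0$ and every $t_*>0$,
\[
\lim_{N\to\infty}\E\sup_{|t|\le t_*}\big|\hat\psi(j/N,T_Nt)-e^{-\ii\omega_jt}\hat\psi(j/N,0)\big|^2=0 .
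\]
Moreover, $(\hat p(j/N))_{j\ne0}$ and $(\Omega(j/N)\hat q(j/N))_{j\ne0}$ converge jointly, in finite-dimensional distributions, to the Fourier coefficients of two independent white noises on $\T$.
\end{theorem}

Thus the momentum fluctuation field converges to a stationary Gaussian field whose Fourier coefficients solve $\ddot P_j=-\omega_j^2P_j$.

For the nonlinear results we need the weak form of \eqref{eq:wave}. Given $W$, put
\[
\cU_\e(u):=\int_\e^1\!\!\int_\T W(\Delta_\eta u)\,dy\,\cJ(\eta)d\eta,\qquad\cA_\e(u;\phi):=\int_\e^1\!\!\int_\T W'(\Delta_\eta u)\,\Delta_\eta\phi\,dy\,\cJ(\eta)d\eta .
\]
Let $\cU$ and $\cA$ be their limits as $\e\to0$. On periodic functions, $\cJ(\eta)d\eta$ on $(0,1)$ acts as $\eta^{-\theta}d\eta$ on $(0,\infty)$. The weak form is
\begin{equation}\label{eq:weak}
\int_\T\big(\partial_tu(t)-\partial_tu(0)\big)\phi\,dy=-\int_0^t\cA(u(t');\phi)\,dt'
\end{equation}
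for every trigonometric polynomial $\phi$.

\begin{theorem}\label{thm:nonlinear}
Let $2<\theta<\theta_c$, $z=\frac12+\chi$ and $W(r)=br^m$. Under $\nu_N$, let $u^N(x/N,t):=N^{-\chi}q_x(N^zt)$, interpolated linearly in space. The laws of $u^N$ are tight in $C(\T\times\R)$. Every limit point $u$ is stationary in space and time, and the following hold.

(a) For each $t$, $\partial_tu(t)$ is a white noise with its zero mode removed, independent of $u(t)$. The limit $\cA(u(t);\phi)$ exists in mean square, and \eqref{eq:weak} holds almost surely.

(b) The law of $u(t)$ is not Gaussian.

(c) For fixed $j\ne0$, no limit point of the laws of $N^z\omega$ under $\mu_{j/N}$ is a point mass.
\end{theorem}

\begin{remark}
The increments $\Delta_\eta u$ have order $\eta^\chi$, so the integrand of $\cA_\e$ has order $\eta^{-1-\chi}$. The existence of the limit in (a) depends on stochastic cancellations.
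\end{remark}

\subsection{Hydrodynamic limit}

Let $a_N\ge1$ be an amplitude. The associated time and energy scales are
\[
T_N:=N^{\frac{\theta-1}2}a_N^{1-\frac m2},\qquad\Lambda_N:=Na_N^2T_N^{-2}=N^{2-\theta}a_N^m .
\]
We consider two regimes.

\smallskip
(T) \emph{Thermal amplitude}: $\theta<2$, $a_N=1$, and $W(r):=\bar V(r|0)$.

(L) \emph{Large amplitude}: $\theta<m+1$, $T_N/\tau(N)\to0$, and $W(r):=br^m$.
\smallskip

Here and in Section \ref{sec:p4}, a vector $g$ is identified with the step function $g_{\lfloor Ny\rfloor}$ on $\T$, and $\phi^N_x$ is the average of $\phi$ on $[x/N,(x+1)/N)$. Fix $u_0,v_0\in C^\infty(\T)$ with zero mean. Start the chain from the translate of $\nu_N$ by $(a_Nu_0^N,a_NT_N^{-1}v_0^N)$, and put
\[
u^N(t):=a_N^{-1}q(T_Nt),\qquad\cE(u,v):=\tfrac12\|v\|_{L^2(\T)}^2+\cU(u),\qquad\cE_0:=\cE(u_0,v_0).
\]
We use the topology in which each Fourier coefficient of $u^N$ and of $\partial_tu^N$ converges locally uniformly in $t\ge0$.

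\begin{theorem}\label{thm:hydro}
Assume (T) or (L).

(a) The laws of $u^N$ are tight. Every limit point $u$ has initial data $(u_0,v_0)$, satisfies \eqref{eq:weak} for all $t\ge0$ almost surely, and obeys $\E\,\cE(u(t),\partial_tu(t))\le\cE_0$ for every $t$.

(b) Let also $\theta<m-1$. For some $t_*>0$, equation \eqref{eq:wave} has a solution $\bar u\in C^3(\T\times[0,t_*])$ with data $(u_0,v_0)$. On every interval $[0,t_*]$ on which such a solution exists, $u^N\to\bar u$ in probability.
\end{theorem}

\begin{remark}
Momenta of order one, as in \cite{S1}, correspond to $a_N=T_N=N^{(\theta-1)/m}$. This choice satisfies (L) for every $\theta<m+1$. Part (b) always includes the range $1<\theta<3$ of \eqref{eq:suda}. For $\theta<\theta_c$, condition (L) only says that $a_N\gg s(N)$.
\end{remark}

\begin{remark}
In regime (T) the FPUT potential gives $W(r)=\frac12\big(1+6\int a^2\varpi(da)\big)r^2+\frac14r^4$. The wave carries an energy of order $N^{2-\theta}$. For $\theta>3/2$ this is smaller even than the fluctuations of the thermal energy.
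\end{remark}

\section{Proof of Theorem \ref{thm:scale}}\label{sec:p1}

Write $\rho_B:=\rho_B(q)$. Direct summation in each of the five cases gives
\begin{equation}\label{eq:sum1}
\sum_{n\ge1}n^{-\theta}s(n)^{m-2}\min(1,n/\ell)^2\asymp\ell^{-2}\sum_{n\le\ell}n^{2-\theta}s(n)^{m-2}\asymp\tau(\ell)^{-2},
\end{equation}
\begin{equation}\label{eq:sum2}
\frac1N\sum_{k\in\K_N}\tau(1/|k|)^2\sin^2(\pi kn)\gtrsim s(n)^2,\qquad1\le n\le N/2 .
\end{equation}
For \eqref{eq:sum2} one uses that each interval $[i/n,(i+1)/n]$ contains at least $N/(4n)$ points of $N^{-1}\Z$ with $\sin^2(\pi kn)\ge1/2$. We also note that
\begin{equation}\label{eq:ident}
\tau(\ell)^2=\ell^{\theta-1}s(\ell)^{2-m}\quad(\theta<\theta_c),\qquad\tau(\ell)^2=\ell\,s(\ell)^2\quad(\theta>2).
\end{equation}

\subsection{Coercivity of the Hessian}

Since $V''\gtrsim1$, we have $|g|_A^2\gtrsim\sum_{x,n}J_n|\nabla_ng(x)|^2\ge\sum_x|\nabla_1g(x)|^2$. Hence (F1) gives the harmonic bounds
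\begin{equation}\label{eq:harm}
S(k)\lesssim\min(|k|^{1-\theta},|k|^{-2}),\qquad\sigma_n^2\lesssim n .
\end{equation}
The next lemma measures how much the chain is stiffened by its own fluctuations.

\begin{lemma}\label{lem:coer}
For every interval $B$ of length $\ell$, and all $q$ and $g$,
\[
\sum_{x<y\in B}V''(q_y-q_x)|g_y-g_x|^2\gtrsim\ell^2(1+\rho_B)^{m-2}\rho_B(g)^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is real and $q_B=g_B=0$. Let $\operatorname{Av}$ be the average over $(x,y)\in B^2$. Write
\[
(q_x-q_y)(g_x-g_y)=(q_xg_x+q_yg_y)-(q_xg_y+q_yg_x).
\]
The two brackets on the right are orthogonal for $\operatorname{Av}$, and the second has mean square at least $2\rho_B^2\rho_B(g)^2$. Now $|r|^{m-2}\ge(\rho_B^2/2)^{(m-4)/2}(r^2-\rho_B^2/2)$ for all $r$, and $\operatorname{Av}(g_x-g_y)^2=2\rho_B(g)^2$. Therefore
\[
\operatorname{Av}\,|q_x-q_y|^{m-2}(g_x-g_y)^2\ge(\rho_B^2/2)^{(m-4)/2}\rho_B^2\,\rho_B(g)^2 .
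\]
The claim follows from $V''(r)\gtrsim1+|r|^{m-2}$.
\end{proof}

\subsection{The orders of $\sigma_n$ and $\Omega$ when $\theta\ne\theta_c$}

We first prove $\sigma_n\lesssim s(n)$. For $\theta<2$ and for $\theta>\theta_c$ this follows from \eqref{eq:harm}.

In the remaining cases let $Q_\ell:=\E\rho_B^2$, where $|B|=\ell$. We have
\[
Q_\ell=\frac1N\sum_kS(k)\rho_B(\ek)^2,\qquad\sigma_n^2=\frac4N\sum_kS(k)\sin^2(\pi kn),
\]
so $\sigma_n^2\lesssim Q_\ell$ for $n<\ell$. It is thus enough to prove $Q_\ell\lesssim s(\ell)^2$ for dyadic $\ell\le N$. Let $B$ have length $2\ell$ and halves $B',B''$, and put $G(g):=\frac12(g_{B'}-g_{B''})$. Then
\[
Q_{2\ell}=Q_\ell+\Var G(q),\qquad|G(g)|\le\rho_B(g).
\]

Let $2<\theta<\theta_c$. By \eqref{eq:poinc}, $|G(D)|^m\lesssim\ell^{\theta-2}U(q+D|q)$. So \eqref{eq:conc} gives $\Var G(q)\lesssim\ell^{2\chi}$. Summing over dyadic scales, we get $Q_\ell\lesssim\ell^{2\chi}$.

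Let $\theta=2$. For any interval, $|\rho_B(q+D)-\rho_B(q)|^2\le\rho_B(D)^2\lesssim U(q+D|q)$. By \eqref{eq:conc}, $\rho_B-\E\rho_B$ has Gaussian tails, uniformly in $B$. Hence
\begin{equation}\label{eq:neg2}
\E(1+\rho_B)^{-r}\lesssim(1+Q_{|B|})^{-r/2},\qquad r>0 .
\end{equation}
Lemma \ref{lem:coer} gives $|\partial G|_{A^{-1}}^2\lesssim(1+\rho_B)^{2-m}$. By (F1), $Q_{2\ell}-Q_\ell\lesssim(1+Q_{2\ell})^{1-m/2}$. So $(1+Q_\ell)^{m/2}$ increases by a bounded amount at each dyadic step, and $Q_\ell\lesssim s(\ell)^2$.

Since $\sigma_n=\sigma_{N-n}$, we now have $\kappa_n\lesssim s(n)^{m-2}$ for all $n<N$. By \eqref{eq:sum1}, $\Omega(k)\lesssim1/\tau(1/|k|)$. Then $S\ge\Omega^{-2}$ and \eqref{eq:sum2} give $\sigma_n\gtrsim s(n)$ for $n\le N/2$. Finally, keeping the terms $n\le1/(2|k|)$ in $\Omega(k)^2$ and using \eqref{eq:sum1} again, we get $\Omega(k)\gtrsim1/\tau(1/|k|)$.

\subsection{The case $\theta=\theta_c$}\label{sec:crit}

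Writing $\nabla_ng$ as a sum of nearest neighbor differences, we have
\begin{equation}\label{eq:zeta}
\begin{gathered}
\langle g,(A-\bar A)\ek\rangle=\sum_{y\in\Z_N}\zeta_y\nabla_1g(y),\\
\zeta_y:=\sum_nJ_n\sum_{x=y-n+1}^y\big(V''(\nabla_nq(x))-\kappa_n\big)\nabla_n\ek(x).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:zeta}
If $\theta=\theta_c$, then $\|\zeta_y\|_4\lesssim\Omega(k)$ and $\delta(k)\lesssim1$.
\end{lemma}

\begin{proof}
By translation invariance and (F2), the first claim reduces to a bound on $\|\zeta_0\|_2$. We have $\E\zeta_0=0$ and $\partial_g\zeta_0=\sum_{|y|<N}\xi_y\nabla_1g(y)$. Here $\xi_y$ is the sum of $J_nV'''(\nabla_nq(x))\nabla_n\ek(x)$ over the integers $x,n$ with $0,y\in[x,x+n)$. Thus
\[
\|\xi_y\|_2\lesssim\sum_{n>|y|}c_n,\qquad c_n:=nJ_n(1+\sigma_n)^{m-3}|\sin\pi kn| .
\]
By (F1), the bound $|g|_A^2\gtrsim\sum|\nabla_1g|^2$ and Hardy's inequality,
\[
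\|\zeta_0\|_2^2\lesssim\sum_{y\ge0}\Big(\sum_{n>y}c_n\Big)^2\le4\sum_nn^2c_n^2\lesssim\sum_nJ_n\kappa_n\sin^2(\pi kn)\cdot n^{4-\theta}(1+\sigma_n)^{m-4}.
\]
By \eqref{eq:harm}, $n^{4-\theta}(1+\sigma_n)^{m-4}\lesssim n^{\theta_c-\theta}=1$. This proves the first claim. The second follows from \eqref{eq:BL}, since $|(A-\bar A)\ek|^2_{A^{-1}}\lesssim\sum_y|\zeta_y|^2$.
\end{proof}

So $S\asymp\Omega^{-2}$, and it remains to solve this relation. For $1\le\ell\le N/2$ let $K(\ell):=\sum_{n\le\ell}n^2J_n\kappa_n\gtrsim1$. By \eqref{eq:harm}, $n^2J_n\kappa_n\lesssim1/n$. Hence
\[
\Omega(k)^2\asymp k^2K\Big(\frac1{2|k|}\Big),\qquad K(\ell)\le K(\ell')\lesssim K(\ell)\Big(1+\log\frac{\ell'}\ell\Big)\quad(\ell\le\ell').
\]
It follows that, for $n\le N/2$,
\[
\sigma_n^2\asymp\frac1N\sum_k\frac{\sin^2\pi kn}{k^2K(1/(2|k|))}\asymp\frac n{K(n)}\gtrsim1 .
\]
Therefore $K(n)-K(n-1)\asymp n^{-1}K(n)^{1-m/2}$, that is, $K(n)^{m/2}-K(n-1)^{m/2}\asymp1/n$. We obtain $K(n)\asymp\log^{2/m}(1+n)$, which gives the stated orders of $\sigma_n$, $\Omega$ and $S$.

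\subsection{Bounds on the inverse Hessian}

\begin{lemma}\label{lem:neg}
For $\theta>1$, $r>0$ and $|B|=\ell$, we have $\E(1+\rho_B)^{-r}\lesssim s(\ell)^{-r}$.
\end{lemma}

\begin{proof}
The claim is trivial if $\theta<2$ or if $\ell$ is bounded. For $\theta=2$ it follows from \eqref{eq:neg2}, because $Q_\ell=\ell^{-2}\sum_{x<y\in B}\sigma_{y-x}^2\gtrsim s(\ell)^2$.

Let $\theta>2$. Fix an integer $d>r$, and take $B=[0,\ell)$ with $\ell>2d$. For $1\le i\le d$ put $f^i_x:=\sin(2\pi ix/\ell)1_B(x)$ and $Y_i:=\ell^{-1}\langle f^i,q\rangle$. Bessel's inequality gives $\rho_B\ge|Y|$.

Let $f=\sum_ic_if^i$ with $|c|=1$. Then $\sum_x|\nabla_nf(x)|^2\lesssim\ell\min(1,n/\ell)^2$, so $\langle f,\bar Af\rangle\lesssim\ell/\tau(\ell)^2$ by \eqref{eq:sum1}. By \eqref{eq:ibp},
\[
\ell/2=\E[\langle f,q\rangle\,\partial_fU]\le\|\langle f,q\rangle\|_2\,\langle f,\bar Af\rangle^{1/2}.
\]
With \eqref{eq:ident}, this shows that all eigenvalues of the covariance of $Y$ are $\gtrsim s(\ell)^2$. By (F4), $\nu_N(\rho_B\le ts(\ell))\lesssim t^d$ for all $t>0$. As $d>r$, the lemma follows.
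\end{proof}

\begin{lemma}\label{lem:dual}
Let $\theta<\theta_c$. If $h=h(q)$ has zero sum on each interval of an $\ell$-partition, then
\[
\E|h|_{A^{-1}}^2\lesssim\tau(\ell)^2\sum_x\|h_x\|_4^2 .
\]
\end{lemma}

\begin{proof}
We have $|\langle h,g\rangle|\le\sum_B(|B|\sum_{x\in B}|h_x|^2)^{1/2}\rho_B(g)$. By Lemma \ref{lem:coer}, $|g|_A^2\gtrsim\ell^{2-\theta}\sum_B(1+\rho_B)^{m-2}\rho_B(g)^2$. Hence
\[
|h|_{A^{-1}}^2\lesssim\ell^{\theta-1}\sum_B(1+\rho_B)^{2-m}\sum_{x\in B}|h_x|^2 .
\]
Take expectations, and use the Schwarz inequality, Lemma \ref{lem:neg} and \eqref{eq:ident}.
\end{proof}

We record two consequences for $\theta<\theta_c$. First, the choice $\ell=N$ and (F1) give, for every polynomial $G$ in the variables $q_x$,
\begin{equation}\label{eq:var}
\Var G\lesssim\tau(N)^2\sum_x\|\partial G/\partial q_x\|_4^2 .
\end{equation}
Second, take $\ell=\lceil1/|k|\rceil$ and $h=\ek-\Pi\ek$. The average of $h$ over the $N$ rotations of the partition is $\lambda\ek$, where $\lambda=N^{-1}\sum_B|B|\rho_B(\ek)^2\gtrsim1$. By convexity,
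\begin{equation}\label{eq:ek}
\E|\ek|_{A^{-1}}^2\lesssim N\tau(1/|k|)^2 .
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:scale}}

The bound $S(k)\lesssim\tau(1/|k|)^2$ follows from \eqref{eq:BL} and \eqref{eq:ek} if $\theta<\theta_c$, from Section \ref{sec:crit} if $\theta=\theta_c$, and from \eqref{eq:harm} if $\theta>\theta_c$. The reverse bound follows from $S\ge\Omega^{-2}$.

By \eqref{eq:defect}, $\int\omega^2d\mu_k=\|\frac d{dt}\hat p(k,t)\|_2^2=\Omega(k)^2$. Since $\hat p=\frac d{dt}\hat q$, the measure $\mu_k$ is $\omega^2$ times the spectral measure of $\hat q(k,\cdot)$, whose mass is $S(k)$. Thus $\int\omega^{-2}d\mu_k\le S(k)$. \qed

\subsection{Proof of Corollary \ref{cor}}

(a) Let $t=\tau(\ell)$ and $w(k):=\|\hat q(k,t)-\hat q(k,0)\|_2^2$. Then $\|q_0(t)-q_0(0)\|_2^2=N^{-1}\sum_kw(k)$. From $w(k)\le\min(t^2,4S(k))$ and Theorem \ref{thm:scale} we get the upper bound $Ct^2/\ell=Cs(\ell)^2$.

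By stationarity, $\|\hat q(k,t)-\hat q(k,0)-t\hat p(k,0)\|_2\le t^2\Omega(k)/2$. So $w(k)\ge t^2/4$ when $t\Omega(k)\le1$. For $c$ small this holds for all $|k|\le c/\ell$. There are $\gtrsim N/\ell$ such $k$, which gives the lower bound.

(b) The equations of motion give
\[
\frac d{dt}\langle f,e\rangle=-\frac12\sum_{x,n}J_n\nabla_nf(x)\,(p_x+p_{x+n})\,V'(\nabla_nq(x)).
\]
Integrating first over the Gaussian vector $p$, we find
\[
\Big\|\frac d{dt}\hat e(k,t)\Big\|_2\lesssim\sum_{n\ge1}n^{-\theta}s(n)^{m-1}\min(1,n|k|).
\]
This is $O(|k|^{\theta-1})$ for $\theta<2$, $O(|k|\log^2|k|)$ for $\theta=2$, and $O(|k|)$ for $\theta>2$. For $\theta\le\theta_c$ it is therefore $o(1/\tau(1/|k|))$. \qed

\section{Proof of Theorem \ref{thm:linear}}\label{sec:p2}

The main step is a Boltzmann--Gibbs principle which holds at fixed time.

\begin{proposition}\label{prop:BG}
If $\theta\le2$ or $\theta=\theta_c$, then $\delta(j/N)\to0$ for every fixed $j\ne0$.
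\end{proposition}

For $\theta\le2$ the effective coupling at scale $N$ is
\[
\gamma_N:=\frac{\tau(N)^2}{Ns(N)^2}=N^{\theta-2}s(N)^{-m}\longrightarrow0 .
\]
Since $\E q_0^2=Q_N\asymp s(N)^2$, \eqref{eq:var} and (F2) give a law of large numbers. For deterministic $|w_x|\le1$ and each integer $\alpha\ge1$,
\begin{equation}\label{eq:LLN}
\Big\|\frac1N\sum_xw_x\big(q_x^\alpha-\E q_0^\alpha\big)\Big\|_2^2\lesssim\gamma_N\,s(N)^{2\alpha}\qquad(\theta\le2).
\end{equation}

We first deduce the theorem from the proposition.

\subsection{Proof of Theorem \ref{thm:linear}}

We claim that $T_N\Omega(j/N)\to\omega_j$. If $\theta=\theta_c$, the bound $n^2J_n\kappa_n\lesssim1/n$ gives
\[
\Omega(j/N)^2=(2\pi j/N)^2\big(K(N/2)+O(1)\big).
\]
The claim follows, since $K(N/2)\to\infty$.

Let $\theta\le2$. Put $\bar\kappa_N:=\E V''(X-X')\asymp s(N)^{m-2}$, where $X,X'$ are independent copies of $q_0$. The difference $\kappa_n-\bar\kappa_N$ is a fixed linear combination of the covariances $\Cov(q_0^\alpha,q_n^{\alpha'})$ with $\alpha+\alpha'\le m-2$. By translation invariance, a Fourier coefficient in $n$ of such a covariance is the covariance of two averages of the form \eqref{eq:LLN}. Hence
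\[
\frac1N\sum_{n=1}^{N-1}w(n/N)\frac{\kappa_n}{\bar\kappa_N}\longrightarrow\int_0^1w\,d\eta
\]
for trigonometric polynomials $w$. Since $\kappa_n\lesssim\bar\kappa_N$, this extends to bounded Riemann integrable $w$. Take $w(\eta)=4\cJ(\eta)\sin^2(\pi j\eta)$. This gives
\[
\Omega(j/N)^2=N^{1-\theta}\bar\kappa_N\big(C_1(\theta)|2\pi j|^{\theta-1}+o(1)\big).
\]
For $\theta<2$ we have $\bar\kappa_N\to\bar V''(0)$ by Appendix \ref{app:marg}. The claim is proved.

Let $k=j/N$. By \eqref{eq:psi}, Duhamel's formula, stationarity and \eqref{eq:defect},
\[
\Big\|\sup_{|t|\le t_*}\big|\hat\psi(k,T_Nt)-e^{-\ii\Omega(k)T_Nt}\hat\psi(k,0)\big|\Big\|_2\le2t_*T_N\Omega(k)\sqrt{\delta(k)}\longrightarrow0 .
\]
As $\|\hat\psi(k,0)\|_2$ is bounded, the first assertion follows.

The variables $\hat p(j/N)$ already have the required law, and they are independent of $q$. Consider a finite sum $Y=\sum_jc_j^*\Omega(j/N)\hat q(j/N)$ with $c_{-j}=c_j^*$. Let $f$ be the real vector with $\hat f(j/N)=c_j/\Omega(j/N)$. Then
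\[
\partial_fY=|c|^2,\qquad\|Y-\partial_fU\|_2^2=\sum_j|c_j|^2\delta(j/N)\longrightarrow0 .
\]
By \eqref{eq:ibp}, the function $\varphi_N(\xi):=\E e^{\ii\xi Y}$ satisfies $\varphi_N'(\xi)=-|c|^2\xi\varphi_N(\xi)+o(1)$, uniformly in $\xi$. Hence $\varphi_N(\xi)\to e^{-|c|^2\xi^2/2}$. \qed

\subsection{Proof of Proposition \ref{prop:BG} when $\theta\le2$}

Let $k=j/N$, $s=s(N)$ and $\Omega=\Omega(k)$, so that $\Omega^2\asymp\tau(N)^{-2}=N^{1-\theta}s^{m-2}$. By \eqref{eq:BL} we must show that $\E|(A-\bar A)\ek|_{A^{-1}}^2=o(N\Omega^2)$.

For the short bonds, $\bar A^<\ek=\lambda\ek$ with
\[
0\le\lambda\lesssim s^{m-2}\sum_{n\le\e N}n^{-\theta}(n/N)^2\lesssim\e^{3-\theta}\Omega^2 .
\]
By \eqref{eq:short} and \eqref{eq:ek}, $\E|(A^<-\bar A^<)\ek|_{A^{-1}}^2\lesssim\e^{3-\theta}N\Omega^2$.

For the long bonds put $h:=(A^>-\bar A^>)\ek$. Then $\E h_x=0$ and $\|h_x\|_4\lesssim_\e\Omega^2$. Fix $M\ge1$ and take an $\lfloor N/M\rfloor$-partition. Lemma \ref{lem:dual} gives, for large $N$,
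\[
\E|h-\Pi h|_{A^{-1}}^2\lesssim_\e\tau(N/M)^2N\Omega^4\lesssim M^{1-\theta}N\Omega^2 .
\]

Up to a constant, $(\Pi h)_x$ is a linear combination of the variables $V''(\nabla_nq(x'))$ with coefficients $O_{\e,M}(N^{-1-\theta})$. At most $2N$ of these variables depend on a given $q_y$. So
\[
\|\partial(\Pi h)_x/\partial q_y\|_4\lesssim_{\e,M}N^{-\theta}s^{m-3}\asymp\Omega^2/(Ns).
\]
By (F2) and \eqref{eq:var}, $\|(\Pi h)_x\|_4^2\lesssim_{\e,M}\gamma_N\Omega^4$. Lemma \ref{lem:dual} with $\ell=N$ now gives $\E|\Pi h|_{A^{-1}}^2\lesssim_{\e,M}\gamma_NN\Omega^2$.

Altogether $\limsup_N\delta(j/N)\le C\e^{3-\theta}+C_\e M^{1-\theta}$. Let $M\to\infty$ and then $\e\to0$. \qed

\subsection{Proof of Proposition \ref{prop:BG} when $\theta=\theta_c$}

In Lemma \ref{lem:zeta} we used only the stiffness of the nearest neighbor bonds. We now use that of many scales. Fix $M$, and let $\ell$ range over the powers of two up to $M$. Put
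\[
\mathcal D_\ell g(x):=\ell^{-2}\sum_{0\le i,i'<\ell}\nabla_1g(x+i+i'),\qquad B(x,\ell):=[x,x+2\ell).
\]
The number $\ell\,\mathcal D_\ell g(x)$ is the difference of the averages of $g$ on the two halves of $B(x,\ell)$. Its modulus is therefore at most $2\rho_{B(x,\ell)}(g)$. A bond of length $n$ lies in at most $2\ell$ of the intervals $B(x,\ell)$, and only if $n<2\ell$. Moreover $\sum_{\ell>n/2}\ell^{-\theta}\lesssim J_n$. Summing Lemma \ref{lem:coer} with weights $\ell^{-1-\theta}$, we obtain
\begin{equation}\label{eq:multi}
|g|_A^2\gtrsim\sum_\ell\ell^{3-\theta}\sum_x(1+\rho_{B(x,\ell)})^{m-2}|\mathcal D_\ell g(x)|^2,
\end{equation}
with a constant independent of $M$.

Let $\beta_\ell:=\ell^{3-\theta}s(\ell)^{m-2}=\log^{2/m-1}(1+\ell)$ and $Z_M:=\sum_\ell\beta_\ell$. Then $Z_M\to\infty$ as $M\to\infty$. We split \eqref{eq:zeta} as
\[
\langle\zeta,\nabla_1g\rangle=\sum_\ell\frac{\beta_\ell}{Z_M}\langle\zeta,\mathcal D_\ell g\rangle+\langle\zeta',\nabla_1g\rangle,
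\]
where $\zeta'_y$ is a convex combination of the differences $\zeta_y-\zeta_{y-i}$, $0\le i<2M$.

By \eqref{eq:multi} and the Schwarz inequality, the squared dual norm of the first term is at most
\[
C\sum_\ell\frac{\beta_\ell}{Z_M^2}\sum_x|\zeta_x|^2\Big(\frac{s(\ell)}{1+\rho_{B(x,\ell)}}\Big)^{m-2}.
\]
By Lemmas \ref{lem:zeta} and \ref{lem:neg}, its expectation is $\lesssim N\Omega(k)^2/Z_M$. For the second term,
\[
\|\zeta_y-\zeta_{y-1}\|_2\lesssim\sum_nJ_n\kappa_nn|k|\lesssim|k|,
\]
so its expected squared dual norm is $\lesssim NM^2k^2$. By \eqref{eq:BL},
\[
\delta(k)\lesssim Z_M^{-1}+M^2k^2/\Omega(k)^2 .
\]
Theorem \ref{thm:scale} gives $k^2/\Omega(k)^2\to0$ as $k\to0$. Let $N\to\infty$ and then $M\to\infty$. \qed

\section{Proof of Theorem \ref{thm:nonlinear}}\label{sec:p3}

In this section $0<\chi<1/2$ and $m\chi=\theta-2$.

\subsection{Tightness}

By Theorem \ref{thm:scale} and (F2), $\|\nabla_nq(x)\|_r\lesssim n^\chi$ for every $r$. Comparing $q_x$ with its average on an interval of length $\ell$, we get
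\[
\|q_x(t)-q_x(0)\|_r\le2\|q_x-q_B\|_r+|t|\,\|p_B\|_r\lesssim(\ell-1)^\chi+|t|\ell^{-1/2}.
\]
For $0<|t|\le N^z$ choose $\ell=\lceil|t|^{1/z}\rceil$. The right side is then $\lesssim|t|^{\chi/z}$. Thus $\|u^N(y,t)\|_r\lesssim1$, and
\[
\|u^N(y,t)-u^N(y',t')\|_r\lesssim|y-y'|^\chi+|t-t'|^{\chi/z}.
\]
Kolmogorov's criterion gives tightness. The limit points inherit stationarity and these moment bounds. We fix a convergent subsequence.

\subsection{Proof of (a)}

Let $\phi$ be a real trigonometric polynomial with zero mean, and put $f_x:=N^\chi\phi(x/N)$. Let $I_N(t):=N^{-1}\sum_xu^N(x/N,t)\phi(x/N)$. Then
\begin{equation}\label{eq:IN}
\dot I_N(t)=N^{-z}\langle f,p(N^zt)\rangle,\qquad\ddot I_N(t)=-\partial_fU(q(N^zt)).
\end{equation}
For $2\le i\le m$ and every $r$,
\begin{equation}\label{eq:der}
\|\partial_f^iU^<\|_r\lesssim N\sum_{n\le\e N}n^{-2}(n/N)^{i(1-\chi)}\lesssim\e^{1-2\chi},\qquad\|\partial_f^iU\|_r\lesssim1 .
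\end{equation}
By \eqref{eq:ibp} and (F2), the second bound also holds for $i=1$. Hence $\dot I_N$ is tight in $C(\R)$. At a fixed time it is Gaussian, independent of $u^N(t)$, and its variance tends to $\int\phi^2$. This identifies the law of $\partial_tu(t)$.

Translation invariance gives $\E\,\partial_fU^<=0$. The gradient of $\partial_fU^<$ is $A^<f$. So (F1), \eqref{eq:short} and \eqref{eq:der} give
\begin{equation}\label{eq:UV}
\|\partial_fU^<\|_2^2\le\E\,\partial_f^2U^<\lesssim\e^{1-2\chi}.
\end{equation}
On the other hand, $\partial_fU^>$ is a Riemann sum for $\cA_\e(u^N;\phi)$, with $W'$ replaced by $N^{-(m-1)\chi}V'(N^\chi\,\cdot)$. This polynomial converges to $W'$. By tightness and the moment bounds,
\begin{equation}\label{eq:IR}
\|\partial_fU^>-\cA_\e(u^N(0);\phi)\|_2\longrightarrow0 .
\end{equation}
The functional $\cA_\e(\cdot;\phi)$ is continuous on $C(\T)$. By \eqref{eq:UV} and \eqref{eq:IR}, $\cA_\e(u(t);\phi)$ is Cauchy in mean square as $\e\to0$, uniformly in $t$. Integrate \eqref{eq:IN} in time, let $N\to\infty$, and then let $\e\to0$. This gives \eqref{eq:weak}.

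\subsection{Proof of (b)}

From now on $\phi(y)=\cos2\pi jy$. The derivative $\partial_f^mU=m!\,b\sum_{x,n}J_n(\nabla_nf(x))^m$ is a constant, and it has order one.

Let $G$ be a polynomial such that $\partial_f^iG=\partial_f^mU$ for some $1\le i<m$. Integrating by parts $i$ times, we get
\[
\partial_f^mU=(-1)^i\,\E\big[G\,e^U\partial_f^ie^{-U}\big].
\]
The factor $e^U\partial_f^ie^{-U}$ is a universal polynomial in $\partial_fU,\dots,\partial_f^iU$, so it is bounded in $L^2$. Hence $\|G\|_2\gtrsim1$. In particular, for every linear function $Z$ of $q$,
\begin{equation}\label{eq:nondeg}
\|\partial_fU-Z\|_2\gtrsim1,\qquad\Var\partial_f^2U\gtrsim1 .
\end{equation}

Write $u$ for $u(0)$. By \eqref{eq:ibp}, \eqref{eq:UV} and \eqref{eq:IR}, we have $\E\,\partial_\phi G(u)=\E[G(u)\cA(u;\phi)]$ for every polynomial $G$ in finitely many Fourier coefficients. In particular $Z:=\int u\phi\,dy$ is not almost surely zero.

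Suppose that $u$ is Gaussian. It is centered and stationary, so $Z$ is independent of the other real Fourier coefficients. Gaussian integration by parts gives $\E\,\partial_\phi G(u)=\lambda\E[G(u)Z]$ for a constant $\lambda$. Polynomials are dense in a Gaussian $L^2$ space, so $\cA(u;\phi)=\lambda Z$. By \eqref{eq:UV} and \eqref{eq:IR}, $\|\partial_fU-\lambda\int u^N(0)\phi\,dy\|_2\to0$. This contradicts \eqref{eq:nondeg}.

\subsection{Proof of (c)}

Let $L$ be the generator of the dynamics sped up by $N^z$. It is skew-adjoint on $L^2(\nu_N)$, and its domain contains the polynomials. Put $Y:=N^{-z}\langle f,p\rangle=\operatorname{Re}\hat p(j/N)$. Let $\tilde\mu_N$ be the law of $N^z\omega$ under $\mu_{j/N}$. The spectral measure of $|L|$ in the vector $Y$ is $\tilde\mu_N/2$, and
\[
LY=-\partial_fU,\qquad L^2Y=-N^z\langle Af,p\rangle .
\]
For $i=1,2$, the derivative of $\partial_f^iU^>$ with respect to any $q_x$ is $O_\e(N^{-1-\chi})$ in every $L^r$. Hence $\|L\partial_f^iU^>\|_r\lesssim_\e1$. Together with \eqref{eq:UV}, this gives
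\[
\|1_{\{|L|>M\}}LY\|_2\le C\e^{1/2-\chi}+C_\e/M .
\]
So $\omega^2$ is uniformly integrable under the measures $\tilde\mu_N$. If $\tilde\mu_N$ converged to a point mass at $\omega_0$ along a subsequence, we would therefore have
\begin{equation}\label{eq:sharp}
\|(1-L)^{-1}(L^2+\omega_0^2)Y\|_2^2=\frac12\int\frac{(\omega^2-\omega_0^2)^2}{1+\omega^2}\,d\tilde\mu_N\longrightarrow0 .
\end{equation}

Let $\Phi:=\partial_f^2U^>-\E\,\partial_f^2U^>$. By \eqref{eq:der} and \eqref{eq:nondeg} we can fix $\e$ so that $\E[\Phi\,\partial_f^2U]\gtrsim1$. Integrating over $p$, we find
\[
\E[Y\Phi\cdot(L^2+\omega_0^2)Y]=-\E[\Phi\,\partial_f^2U].
\]
The left side is the scalar product of $(1+L)(Y\Phi)$ and $(1-L)^{-1}(L^2+\omega_0^2)Y$. The first vector is bounded in $L^2$. This contradicts \eqref{eq:sharp}. \qed

\section{Proof of Theorem \ref{thm:hydro}}\label{sec:p4}

Write $a=a_N$ and $\Lambda=\Lambda_N$. In regime (L), \eqref{eq:sum1} gives $T_N^2/\tau(N)^2\gtrsim(s(N)/a)^{m-2}$, so $a/s(N)\to\infty$. In both regimes $\Lambda\to\infty$. In regime (L) this is because $\Lambda\gg Ns(N)^2/\tau(N)^2\gtrsim1$.

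Under $\nu_N$, every Fourier coefficient of $q/a$ and of $T_Np/a$ tends to zero in mean square. For $q/a$ we use \eqref{eq:LLN} in regime (T), and $\|q_0\|_2\lesssim s(N)$ in regime (L). For $T_Np/a$ the variance is at most $1/\Lambda$.

Let $\phi\in C^\infty(\T)$ have zero mean, and put $f:=a\phi^N$. By \eqref{eq:breg},
\[
\E\,U^<(q+f|q)\lesssim Na^2\sum_{n\le\e N}n^{-\theta}s(n)^{m-2}(n/N)^2+\e^{m+1-\theta}\Lambda .
\]
The first term is $\lesssim\e^{3-\theta}\Lambda$ in regime (T). In regime (L) it is $\lesssim Na^2/\tau(N)^2=o(\Lambda)$. Using also \eqref{eq:ibp}, we have
\begin{equation}\label{eq:smooth}
\lim_{\e\to0}\limsup_{N\to\infty}\Lambda^{-1}\E\,U^<(q+f|q)=0,\qquad\|\partial_fU\|_2\lesssim\Lambda^{1/2}.
\end{equation}

\subsection{Local equilibrium}

In the next lemma $X$ and $d$ need not be independent.

\begin{lemma}\label{lem:LE}
For each $N$ let $X,d$ be random vectors in $\X_N$. Suppose that $X$ has the law of $q$ under $\nu_N$, and that the laws of $d$ are tight in $L^m(\T)$. Then, for fixed $\e$, both
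\[
\Lambda^{-1}U^>(X+ad|X)-\cU_\e(d)\quad\text{and}\quad\Lambda^{-1}\big(\partial_fU^>(X+ad)-\partial_fU^>(X)\big)-\cA_\e(d;\phi)
\]
tend to zero in probability.
\end{lemma}

\begin{proof}
Put $\xi:=X/a$, and note that $\Lambda^{-1}J_n=N^{-2}a^{-m}\cJ(n/N)$. Expand $V$ and $V'$ into monomials. Each of the two microscopic expressions becomes a finite combination, with convergent coefficients, of integrals
\[
\iint_{\T^2}\Gamma_N(y,y')\,d(y)^id(y')^{i'}\,\xi(y)^\alpha\xi(y')^{\alpha'}\,dy\,dy',\qquad i+i'+\alpha+\alpha'\le m .
\]
The kernels $\Gamma_N$ are deterministic and uniformly bounded, and they converge almost everywhere to a kernel $\Gamma$.

Let $\mathfrak m_\alpha$ be the moment of order $\alpha$ of $\varpi$ in regime (T), and of the point mass at $0$ in regime (L). For $1<r<\infty$, the functions $\xi^\alpha\otimes\xi^{\alpha'}$ are bounded in probability in $L^r(\T^2)$. Tested against a product of bounded functions, they converge in probability to the constant $\mathfrak m_\alpha\mathfrak m_{\alpha'}$. In regime (T) this follows from \eqref{eq:LLN} and Appendix \ref{app:marg}, and in regime (L) from $a\gg s(N)$. By density and a finite net argument, the convergence is uniform over each compact set of test functions in the dual of $L^r(\T^2)$.

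If $\alpha+\alpha'\ge1$, then $i,i'\le m-1$, and $\Gamma_N\,d^i\otimes d^{i'}$ is tight in $L^{m/(m-1)}(\T^2)$. So we may replace $\xi^\alpha\otimes\xi^{\alpha'}$ by $\mathfrak m_\alpha\mathfrak m_{\alpha'}$. In every term we may then replace $\Gamma_N$ by $\Gamma$, because $d^i\otimes d^{i'}$ is tight in $L^1(\T^2)$. By the definition of $W$, the resulting sums are $\cU_\e(d)$ and $\cA_\e(d;\phi)$.
\end{proof}

\subsection{Proof of (a)}

\emph{Entropy.} Let $\mu^N_t$ be the law of the chain at time $T_Nt$. The flow is invertible and preserves $\nu_N$, so $\Ent(\mu^N_t|\nu_N)$ does not depend on $t$. Since $\mu^N_0$ is a translate of $\nu_N$ and $\E\,\partial H=0$, this entropy equals
\[
\tfrac12\Lambda\|v_0^N\|_{L^2(\T)}^2+\E\,U(q+au_0^N|q)=\Lambda(\cE_0+o(1)).
\]
Here we used \eqref{eq:smooth} for the short bonds. For the long bonds we used Lemma \ref{lem:LE} with $d=u_0^N$, together with the boundedness of $\Lambda^{-1}U^>(q+au_0^N|q)$ in $L^2(\nu_N)$.

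\emph{Coupling.} By (F3), for each $t$ we can write the configuration at time $T_Nt$ as $(X+ad,\,P+aT_N^{-1}w)$, where $(X,P)\sim\nu_N$ and
\begin{equation}\label{eq:coupling}
\E\Big[\tfrac12\|w\|_{L^2(\T)}^2+\Lambda^{-1}U(X+ad|X)\Big]\le\cE_0+o(1).
\end{equation}
Apply \eqref{eq:poinc} with $r=m$ and an $\lfloor N/M\rfloor$-partition, where $M\le N$. This gives
\[
\E\|d-\Pi d\|_{L^m(\T)}^m\lesssim M^{1-\theta}.
\]
The case $M=1$ shows that $\E\|d\|_{L^m(\T)}^m\lesssim1$. Step functions with steps of length at least $1/(2M)$ and with bounded norm form a relatively compact subset of $L^m(\T)$. So the laws of $d$, for all $N$ and $t$, are tight in $L^m(\T)$. Lemma \ref{lem:LE} therefore applies along any sequence of times, and the limits below are uniform in $t$.

\emph{The force.} Let $G_N(t):=\Lambda^{-1}\partial_fU(q(T_Nt))$, so that $\frac{d^2}{dt^2}\int u^N\phi\,dy=-G_N$. By \eqref{eq:breg} and Young's inequality, for every $\gamma>0$,
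\[
|V'(r+r')-V'(r)|\,|r''|\le\gamma V(r+r'|r)+C_\gamma V(r+r''|r).
\]
Hence
\[
\E\big|\partial_fU^<(X+ad)-\partial_fU^<(X)\big|\le\gamma\,\E\,U(X+ad|X)+C_\gamma\E\,U^<(X+f|X).
\]
By \eqref{eq:smooth} and \eqref{eq:coupling}, this term divided by $\Lambda$ vanishes as $N\to\infty$, $\e\to0$ and $\gamma\to0$, in that order. Also $\Lambda^{-1}\partial_fU(X)\to0$ by \eqref{eq:smooth}. By Lemma \ref{lem:LE}, the rest of $G_N(t)$ is close to $\cA_\e(d;\phi)$.

Let $F_M$ be the Fej\'er mean of order $M$. By tightness, $F_Md-d\to0$ in $L^m(\T)$ in probability as $M\to\infty$, uniformly in $N$ and $t$. For fixed $M$, $F_Mu^N(t)-F_Md=F_MX/a\to0$. The functional $\cA_\e(\cdot;\phi)$ is uniformly continuous on bounded subsets of $L^m(\T)$. All the long-bond terms have bounded moments of order $m/(m-1)$, so their convergence also holds in mean. We conclude that
\begin{equation}\label{eq:closure}
\lim_{\e\to0}\limsup_{M\to\infty}\limsup_{N\to\infty}\,\sup_t\,\E\big|G_N(t)-\cA_\e(F_Mu^N(t);\phi)\big|=0 .
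\end{equation}

\emph{The limit.} By \eqref{eq:closure}, $G_N$ is the sum of a process which is small in mean and a process with bounded moments of order $m/(m-1)$. By H\"older's inequality its time integral is equicontinuous in probability. The initial data converge in probability. So the laws of $u^N$ are tight.

Let $u$ be a limit point, and fix $t$. Along the subsequence, the Fourier coefficients of $(d,w)$ converge in law to those of $(u(t),\partial_tu(t))$. By tightness, $d$ converges in law in $L^m(\T)$. Drop the short bonds in \eqref{eq:coupling}, whose contribution is nonnegative. Lemma \ref{lem:LE} and Fatou's lemma give
\[
\E\big[\tfrac12\|\partial_tu(t)\|_{L^2(\T)}^2+\cU_\e(u(t))\big]\le\cE_0 .
\]
Letting $\e\to0$ proves the energy inequality.

Since $|W'(r)r'|\lesssim W(r)+W(r')$, the integral $\cA(u(t);\phi)$ converges absolutely, with bound $C(\cU(u(t))+\cU(\phi))$. Finally, $\cA_\e(F_M\,\cdot;\phi)$ is a continuous function of finitely many Fourier coefficients. Taking the limits in the order of \eqref{eq:closure}, we obtain \eqref{eq:weak}.

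\subsection{Proof of (b)}

The existence of $\bar u$ is proved in Appendix \ref{app:exist}. Let $u$ be a limit point, and put $v=\partial_tu$ and $\bar v=\partial_t\bar u$. Write $(\cdot,\cdot)$ for the scalar product of $L^2(\T)$, $\Delta$ for $\Delta_\eta$, and $\iint$ for integration on $\T\times(0,\infty)$ against $\eta^{-\theta}dy\,d\eta$. The relative energy is
\[
\mathcal R(t):=\tfrac12\|v-\bar v\|_{L^2(\T)}^2+\iint W(\Delta u|\Delta\bar u).
\]
Since $\bar u$ solves \eqref{eq:wave} and conserves $\cE$,
\[
\mathcal R(t)=\cE(u,v)-\cE_0-I(t),\qquad I(t):=(\bar v,v-\bar v)-(\partial_t\bar v,u-\bar u).
\]
The bound on $\cA$ above and the energy inequality allow us to extend \eqref{eq:weak}, by approximation, to the test function $\bar v$. Differentiating \eqref{eq:wave} in time gives $(\partial_t^2\bar v,g)=-\iint W''(\Delta\bar u)\,\Delta\bar v\,\Delta g$ for $g\in L^2(\T)$. Therefore
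\[
\dot I=-\cA(u;\bar v)+\cA(\bar u;\bar v)-(\partial_t^2\bar v,u-\bar u)=-\iint W'(\Delta u|\Delta\bar u)\,\Delta\bar v .
\]
As $I(0)=0$, the energy inequality yields
\[
\E\mathcal R(t)\le\int_0^t\E\iint|W'(\Delta u|\Delta\bar u)|\,|\Delta\bar v|\,dt' .
\]

Put $r:=\Delta(u-\bar u)$. We have $|\Delta\bar u|+|\Delta\bar v|\lesssim\min(1,\eta)$. In regime (T) the integrand is $\lesssim r^2+|r|^m\lesssim W(\Delta u|\Delta\bar u)$. In regime (L) it is
\[
\lesssim\min(1,\eta)^{m-2}r^2+\min(1,\eta)|r|^{m-1}\lesssim\min(1,\eta)^{m-2}r^2+W(\Delta u|\Delta\bar u).
\]
The function $\min(1,\eta)^{m-2}\eta^{-\theta}$ is integrable, because $\theta<m-1$. Also $\|u(t)-\bar u(t)\|_{L^2(\T)}^2\le2t\int_0^t\mathcal R\,dt'$. In both regimes we obtain $\E\mathcal R(t)\le C\int_0^t\E\mathcal R\,dt'$ on $[0,t_*]$. The function $\E\mathcal R$ is bounded, so it vanishes by Gronwall's lemma. Every limit point thus equals $\bar u$ on $[0,t_*]$. \qed

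\appendix

\section{The one-site law when $\theta<2$}\label{app:marg}

\begin{lemma}
If $\theta<2$, the law $\varpi_N$ of $q_0$ under $\nu_N$ converges, with all its moments, as $N\to\infty$.
\end{lemma}

\begin{proof}
All moments are bounded, by \eqref{eq:harm} and (F2). We show that the quadratic Wasserstein distance between $\varpi_N$ and $\varpi_{NM}$ tends to zero as $N\to\infty$, uniformly in $M$. Comparing both $\varpi_N$ and $\varpi_M$ with $\varpi_{NM}$ then shows that the sequence is Cauchy.

Cut $\Z_{NM}$ into $M$ intervals $B$ of length $N$. On $\X_{NM}$ let $\nu\propto e^{-U_{NM}}$ and $\nu'\propto e^{-U'}$, where
\[
U'(q):=\sum_B\big(U_N(q|_B-q_B)+N^{2-\theta}q_B^2\big).
\]
Under $\nu'$, each $q|_B-q_B$ is distributed as the positions under $\nu_N$, and $q_B$ is Gaussian with variance at most $N^{\theta-2}$.

Write both potentials with the weights $n^{-\theta}$, $n\ge1$. The bonds which stay inside one interval $B$ cancel in $U_{NM}-U'$. The other bonds have total weight $\lesssim M\sum_nn^{-\theta}\min(n,N)\lesssim MN^{2-\theta}$. The one-site moments are bounded under both measures. Hence
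\[
\Ent(\nu'|\nu)\le\Ent(\nu'|\nu)+\Ent(\nu|\nu')=\int(U_{NM}-U')\,d(\nu'-\nu)\lesssim MN^{2-\theta}.
\]

Couple $X\sim\nu$ and $Y\sim\nu'$ by (F3). Cut each $B$ into intervals $I$ with lengths in $[\ell,2\ell)$, where $\ell=\lfloor\sqrt N\rfloor$. By \eqref{eq:harm}, $\E X_I^2+\E Y_I^2\lesssim\ell^{\theta-2}$. With \eqref{eq:poinc} for $r=2$, this gives
\[
\frac1{NM}\sum_x\E(Y_x-X_x)^2\lesssim(\ell/N)^{\theta-1}+\ell^{\theta-2}.
\]
Choose a site $x$ uniformly, and let $B$ be its interval. Then $(X_x,Y_x-Y_B)$ is a coupling of $\varpi_{NM}$ and $\varpi_N$ whose cost tends to zero uniformly in $M$.
\end{proof}

\section{Smooth solutions of \eqref{eq:wave}}\label{app:exist}

Assume (T), or (L) with $\theta<m-1$. The linear part of $W'$ contributes $-W''(0)C_1(\theta)(-\Delta)^{(\theta-1)/2}u$ to \eqref{eq:wave} in regime (T), and nothing in regime (L). Every other monomial of $W'$ has a degree $i\ge2$ with $i>\theta$.

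The product estimate in $H^6(\T)$ and the embedding $H^6\subset C^1$ give
\[
\|\Delta_\eta u_1\cdots\Delta_\eta u_i\|_{H^6}\lesssim\min(1,\eta)^{i-1}\|u_1\|_{H^6}\cdots\|u_i\|_{H^6}.
\]
The right side is integrable against $\eta^{-\theta}d\eta$. So the nonlinear part of \eqref{eq:wave} is a sum of bounded multilinear maps on $H^6$. The Fourier multipliers $\cos(t\omega)$ and $\sin(t\omega)/\omega$ of the linear equation are bounded by $1$ and $|t|$. Duhamel's formula and the contraction principle give a solution in $C([0,t_*];H^6)$ for some $t_*>0$.

The linear operator has order less than one. By the equation, the first three time derivatives of the solution are continuous with values in $H^4$. Hence the solution belongs to $C^3(\T\times[0,t_*])$.

\end{document}
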